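\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{frontmatter}

\title{Single-point and global blow-up for fractional parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the blow-up set of nonnegative solutions of
$$
\frac{\partial u}{\partial t}(x,t)+(-\Delta)^s u(x,t)=u^p(x,t),\quad (x,t)\in\R^n\times(0,T),
$$
with $0<s<1$ and $p>1$. When $s=1$, radially decreasing solutions blow up only at the origin, for every $p>1$. We prove that for $0<s<1$ this statement is true if and only if $p>1+\frac{2}{n+2}$. We first establish a quantitative monotonicity estimate, which requires no information on the blow-up rate. Above the threshold it yields single-point blow-up and the optimal bound $u\le C|x|^{-2/(p-1)}$ near the origin. At and below the threshold we show that, for an open and dense set of blow-up data, the solution tends to infinity at every point of $\R^n$. In both ranges we find the exact asymptotic profile of the radially decreasing solutions in this set.
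\end{abstract}

\end{frontmatter}

\section{Introduction}

The fractional Laplacian describes diffusion by jumps of arbitrary length. When it is combined with a superlinear source, solutions may become unbounded in finite time, and a basic question is where this happens. For classical diffusion the singularity is typically confined to a very small set. With long jumps, a growing peak feeds every other point directly, and it is not clear that the singularity can remain confined.

Several tools are available for the qualitative study of such equations. They include the extension of Caffarelli and Silvestre \cite{CS}, the direct method of moving planes \cite{CLL}, and its parabolic versions \cite{CWNH,JW}. Chen, Wu and Wang \cite{CWW} proved that $u_t+(-\Delta)^su=x_1u^p$ has no positive bounded entire solution by an argument in two stages. A maximum principle with a time-dependent barrier first shows that $u$ is monotone. The equation is then tested against a mollified first eigenfunction, and monotonicity makes the resulting differential inequality contradictory. Here we use this scheme for another purpose, namely to locate singularities.

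We consider the Cauchy problem
\begin{equation}\label{main}
\left\{\begin{array}{ll}
\dfrac{\partial u}{\partial t}+(-\Delta)^s u=u^p, & (x,t)\in\R^n\times(0,T),\\[2mm]
u(x,0)=u_0(x), & x\in\R^n,
\end{array}\right.
\end{equation}
where $n\ge1$, $0<s<1$, $p>1$, and
$$
(-\Delta)^s f(x)=C_{n,s}\,P.V.\int_{\R^n}\frac{f(x)-f(y)}{|x-y|^{n+2s}}\,dy
$$
is normalized to have symbol $|\xi|^{2s}$. Throughout, $u_0\ge0$, $u_0\not\equiv0$, and $u_0$ belongs to the space $C_0(\R^n)$ of continuous functions vanishing at infinity. Problem \eqref{main} has a unique maximal mild solution $u\in C([0,T);C_0(\R^n))$, which is positive and classical for $t>0$. If $T<\infty$, then $\|u(\cdot,t)\|_\infty\to\infty$ as $t\to T$, and the \emph{blow-up set} is
$$
B(u)=\{x\in\R^n \mid u(x_j,t_j)\to\infty \mbox{ for some } x_j\to x,\ t_j\to T\}.
$$
Blow-up is called \emph{global} if $B(u)=\R^n$. We write
$$
\tau=T-t,\qquad \beta=\frac1{p-1},\qquad \kappa=\beta^\beta,
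$$
so that $\kappa\tau^{-\beta}$ is the solution of $y'=y^p$ which blows up at time $T$. By \emph{radially decreasing} we mean radial and nonincreasing in $|x|$.

For the regular Laplacian, single-point blow-up was discovered by Weissler \cite{W}. Friedman and McLeod \cite{FM} proved it for radially decreasing solutions in a ball, for every $p>1$; see also \cite{MW}, and \cite{QS} for a full account including the Cauchy problem. For Sobolev subcritical $p$, such solutions have the universal final profile
\begin{equation}\label{localprofile}
u(x,T)\sim\left(\frac{8p}{(p-1)^2}\,\frac{|\log|x||}{|x|^2}\right)^{\beta},\quad x\to0,
\end{equation}
see \cite{HV,MZ,So}.

For nonlocal diffusion with a bounded kernel, P\'erez-Llanos and Rossi \cite{PR} obtained single-point blow-up of symmetric solutions when $p>2$. For spatial discretizations of the semilinear heat equation, Groisman and Rossi \cite{GR} showed that blow-up spreads to finitely many neighboring nodes when $p\le2$. In these two settings the diffusion is a bounded operator.

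For the fractional Laplacian, the Fujita exponent $1+2s/n$ goes back to Sugitani \cite{Su}. Ferreira and de Pablo \cite{FP} proved the bound $\|u(\cdot,t)\|_\infty\le C\tau^{-\beta}$ below this exponent, and also for solutions increasing in time. For $s=1/2$, Deng, Sire, Wei and Wu \cite{DSWW} classified the self-similar blow-up limits under restrictions on $n$, $p$ and the solution. See also \cite{MT} for weighted sources, and \cite{GOX,SWWY} for recent results on the different operator $(\partial_t-\Delta)^s$. These works concern the occurrence of blow-up, its rate, and the behavior on the self-similar scale.

To our knowledge, it has remained open whether the theorem of Friedman and McLeod holds for \eqref{main}, and what replaces \eqref{localprofile}. The answer depends on the exponent
$$
p_*=1+\frac{2}{n+2},
$$
which does not involve $s$ and has no counterpart for $s=1$. Note that $p>p_*$ if and only if $\beta<1+n/2$. We prove three theorems.

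\begin{theorem}\label{thm1}
Let $0<s<1$ and $p>p_*$. Suppose that $u_0$ is radially decreasing and $T<\infty$. Then $B(u)=\{0\}$, and there is a constant $C$, depending on $u$, such that
\begin{equation}\label{upper}
u(x,t)\le C\big(1+|x|^{-\frac{2}{p-1}}\big),\quad x\ne0,\ 0\le t<T.
\end{equation}
\end{theorem}

There is no upper restriction on $p$ here, and nothing is assumed about the blow-up rate.

Let $\mathcal B$ be the set of initial data for which $T<\infty$, with the topology of uniform convergence. For such data one always has $\|u(\cdot,t)\|_\infty\ge\kappa\tau^{-\beta}$. Let $\mathcal G\subset\mathcal B$ be the set of data for which
\begin{equation}\label{rate}
\liminf_{t\to T}\ \tau^{\beta}\|u(\cdot,t)\|_\infty=\kappa .
\end{equation}
For $p\le p_*$ put
$$
H(\tau)=\int_\tau^1\vartheta^{\frac n2-\beta}\,d\vartheta .
$$
As $\tau\to0$, this function tends to infinity, like a power of $\tau$ if $p<p_*$ and like $|\log\tau|$ if $p=p_*$. The next theorem needs no symmetry.

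\begin{theorem}\label{thm2}
Let $0<s<1$ and $p>1$.

(i) The set $\mathcal G$ is open and dense in $\mathcal B$. Moreover, for every nonnegative $\varphi\in C_0(\R^n)$, almost every $A>0$ with $A\varphi\in\mathcal B$ satisfies $A\varphi\in\mathcal G$.

(ii) If $p\le p_*$ and $u_0\in\mathcal G$, then $B(u)=\R^n$. More precisely, there is $c>0$ such that, for $t$ close to $T$,
$$
u(x,t)\ge \frac{c\,H(\tau)}{(1+|x|)^{n+2s}},\quad x\in\R^n.
$$
\end{theorem}

Large multiples of any nonnegative $\varphi\not\equiv0$ belong to $\mathcal B$, so $\mathcal G$ contains radially decreasing data. Hence \emph{single-point blow-up holds for all radially decreasing data in $\mathcal B$ if and only if $p>p_*$.}

\begin{theorem}\label{thm3}
Let $0<s<1$ and $p>1$, and let $u_0\in\mathcal G$ be radially decreasing. Then there is $b>0$ such that
\begin{equation}\label{profile}
u(x,t)=\kappa\,(\tau+b|x|^2)^{-\beta}\,(1+o(1))
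\end{equation}
as $t\to T$, uniformly in $|x|\le R\sqrt\tau$, for every $R>0$. Furthermore:

(i) If $p>p_*$, then \eqref{profile} holds as $(x,t)\to(0,T)$ with no restriction on $|x|^2/\tau$.

(ii) If $p\le p_*$, then, locally uniformly in $\R^n\setminus\{0\}$,
$$
\lim_{t\to T}\frac{u(x,t)}{H(\tau)}=\frac{C_{n,s}\,m}{|x|^{n+2s}},
\qquad m=\kappa\int_{\R^n}(1+b|\xi|^2)^{-\beta}d\xi .
$$
\end{theorem}

\begin{remark}
By Theorem \ref{thm3}(i), the bound \eqref{upper} is optimal. Its exponent is not the scaling exponent $2s/(p-1)$, and the logarithm in \eqref{localprofile} is absent. The constant $b$ is not universal: the scaling $\lambda^{2s\beta}u(\lambda x,\lambda^{2s}t)$ replaces it by $\lambda^{2-2s}b$. We do not determine for which $p$ one has $\mathcal G=\mathcal B$. For $p\le1+\frac{2s}{n+2s}$, radially decreasing blow-up solutions blow up globally whether or not \eqref{rate} holds; see Remark \ref{smallp}.
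\end{remark}

The value of $p_*$ has a simple heuristic explanation. A solution of $u_t=u^p$ with a nondegenerate maximum develops a peak of height $\tau^{-\beta}$ and width $\sqrt\tau$. For $s<1$ this width is much larger than the diffusion length $\tau^{1/2s}$, so the diffusion should not alter the peak. (A similar mechanism operates in the fractal Burgers equation \cite{OP}.) However, the peak feeds distant points at a rate proportional to its mass $\tau^{n/2-\beta}$. This is integrable in time exactly when $p>p_*$.

We now describe the proof of Theorem \ref{thm1}. Moving planes and the mollified eigenfunction of \cite{CWW} give $u_r\le0$ and
$$
u(x,t)\le C(\tau^{-\beta}+|x|^{-2s\beta}).
$$
To confine the peak to $|x|\le C\sqrt\tau$ we need a lower bound for $\zeta=-u_r/r$. For $s=1$, Friedman and McLeod apply the maximum principle to functions such as $\zeta-\eps u^\gamma$. The functions $\zeta$ and $u$ solve equations in dimensions $n+2$ and $n$ respectively, and the mismatch is the local term
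$$
-\Delta_{n+2}u+\Delta_nu=2\zeta,
$$
which is known at a touching point. In the fractional case it becomes
\begin{equation}\label{mismatch}
(-\Delta_{n+2})^su-(-\Delta_n)^su=c_0\int_{\R^{n+2}}\frac{\zeta(y)}{|x-y|^{n+2s}}\,dy .
\end{equation}
This integral has the unfavorable sign, and the touching condition gives no upper bound for it. We therefore work with a barrier which depends on time and is affine in $u$:
$$
J=\zeta-a(t)\Big(u-\frac{p-1}{p}\,\kappa\tau^{-\beta}\Big),\qquad a(t)\approx\frac{\eps}{\tau}.
$$
At a first zero of $J$, the part of \eqref{mismatch} with $|x-y|<\sqrt\tau$ is absorbed by the nonlocal term $(-\Delta_{n+2})^sJ$, up to an error of lower order. The remaining part is controlled by the eigenfunction estimate. Once the peak is confined, a supersolution estimates its effect on the rest of the space, and only there does $p_*$ appear.

Theorem \ref{thm2} rests on the opposite bound $D^2u\ge-C\tau^{-\beta-1}$. We obtain it at the values of $A$ where the blow-up time is differentiable, in the spirit of Struwe's monotonicity trick \cite{St}.

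Section 2 contains the monotonicity estimates. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections 3, 4 and 5. Two auxiliary lemmas are proved in the Appendix.

\section{Monotonicity}

We write $L=(-\Delta)^s$ and $M(t)=\|u(\cdot,t)\|_\infty$. Let $S(t)=e^{-tL}$, and let $G$ be its kernel, so that
\begin{equation}\label{duhamel}
u(t)=S(t)u_0+\int_0^tS(t-t')u^p(t')\,dt'.
\end{equation}
The kernel is radially decreasing, and
\begin{equation}\label{kernel}
G(x,t)\asymp\frac{t}{(t^{1/2s}+|x|)^{n+2s}},\qquad |D_x^kG|\le C_k\,t^{-k/2s}\,G .
\end{equation}
The first estimate is in \cite{BG}. The second follows from it and from the identity $\nabla G_n=-2\pi x\,G_{n+2}$ between the kernels in dimensions $n$ and $n+2$; see \cite{BJ}. By Lemma \ref{reg}, the functions $u$, $u^p$ and $u_t$ have bounded continuous $x$-derivatives of every order on compact subintervals of $(0,T)$. We use the comparison principle for bounded sub- and supersolutions without further comment.

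\begin{lemma}\label{mono}
If $u_0$ is radially decreasing, then so is $u(\cdot,t)$ for $0<t<T$.
\end{lemma}

\noindent{\bf Proof.} Uniqueness shows that $u$ is radial. For $\lambda\le0$ let $\Sigma_\lambda=\{x_1<\lambda\}$, let $x^\lambda$ be the reflection of $x$ in $\partial\Sigma_\lambda$, and set $w_\lambda(x,t)=u(x^\lambda,t)-u(x,t)$. Then $w_\lambda$ is antisymmetric and solves $\partial_tw_\lambda+Lw_\lambda=c_\lambda w_\lambda$, where $c_\lambda$ is symmetric and $0\le c_\lambda\le pM^{p-1}$. Also $w_\lambda(\cdot,0)\ge0$ in $\Sigma_\lambda$. On antisymmetric functions, $S(t)$ acts in $\Sigma_\lambda$ through the kernel $G(x-y,t)-G(x-y^\lambda,t)$, which lies between $0$ and $G(x-y,t)$. Duhamel's formula and Gronwall's inequality for $\sup_{\Sigma_\lambda}w_\lambda^-$ give $w_\lambda\ge0$ in $\Sigma_\lambda$. Hence $u_{x_1}\ge0$ for $x_1\le0$. \qed

\medskip

The next lemma is Kaplan's argument \cite{K} with the test function of \cite{CWW}.

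\begin{lemma}\label{kaplan}
Suppose $T<\infty$. There is $C=C(n,s,p)$ such that
\begin{equation}\label{average}
\int_{B_r(x_0)}u(x,t)\,dx\le Cr^n\big(\tau^{-\beta}+r^{-2s\beta}\big)
\end{equation}
for all $x_0\in\R^n$, $r>0$ and $0<t<T$. If $u_0$ is radially decreasing, then also
\begin{equation}\label{pointwise}
u(x,t)\le C\big(\tau^{-\beta}+|x|^{-2s\beta}\big).
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Let $\lambda_1$ be the first Dirichlet eigenvalue of $L$ in $B_1$. Let $\phi$ be the convolution of a positive first eigenfunction with the standard mollifier supported in $\overline{B_1}$, normalized by $\int\phi=1$. Then $\phi\in C_c^\infty(\R^n)$, $\phi\ge0$, and $\phi>0$ on $\overline{B_1}$. By \cite[Lemma 4.1]{CWW},
$$
L\phi\le\lambda_1\phi\quad\mbox{in }\R^n.
$$
By Jensen's inequality, $\psi(t)=r^{-n}\int u(x,t)\phi((x-x_0)/r)\,dx$ satisfies
\begin{equation}\label{psi}
\psi'\ge\psi^p-\lambda_1r^{-2s}\psi .
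\end{equation}
If $\psi(t)^{p-1}\ge2\lambda_1r^{-2s}$, then $\psi'\ge\psi^p/2$ on $[t,T)$, and so $\psi(t)^{p-1}\le2\beta/\tau$. This proves \eqref{average}. For \eqref{pointwise}, take $x_0=0$ and $r=|x|$, and use Lemma \ref{mono}. \qed

\medskip

Inequality \eqref{psi} also shows that $T<\infty$ for large multiples of any datum. When $\tau\le1$ and $r\ge\sqrt\tau$, we have $r^{-2s\beta}\le\tau^{-\beta}$, so the second term in \eqref{average} can be dropped. The same holds in \eqref{pointwise} for $|x|\ge\sqrt\tau$.

We now come to the main estimate. It holds for every $p>1$.

\begin{proposition}\label{key}
Let $u_0$ be radially decreasing and $T<\infty$, and put $\theta=\frac{p-1}{p}$. There are $\eps>0$ and $t_0<T$ such that
\begin{equation}\label{keyest}
-\frac{u_r}{r}\ge\frac{\eps}{\tau}\big(u-\theta\kappa\tau^{-\beta}\big),\quad r=|x|>0,\ t_0\le t<T.
\end{equation}
\end{proposition}

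\noindent{\bf Proof.} Let $N=n+2$. In this proof $u$ and $\zeta=-u_r/r\ge0$ are regarded as radial functions on $\R^N$, and $L_N$ is the fractional Laplacian there. The constants $c,c_0,c_1,C$ depend only on $n,s,p$. By Lemma \ref{lift},
\begin{equation}\label{system}
\zeta_t+L_N\zeta=pu^{p-1}\zeta,\qquad u_t+L_Nu=u^p+c_0E,
\end{equation}
where
$$
E(x,t)=\int_{\R^N}\frac{\zeta(x+z,t)}{|z|^{n+2s}}\,dz .
$$
Since $\zeta(\cdot,t)\not\equiv0$ for each $t>0$ and the heat kernel is positive, the first equation gives $\zeta>0$ in $\R^N\times(0,T)$.

\smallskip
\emph{Step 1. The touching point.}
Let $\delta=(1-s)/2$ and
$$
a(t)=\frac{\eps}{\tau}\,e^{\tau^\delta},\qquad J=\zeta-a(t)\big(u-\theta\kappa\tau^{-\beta}\big).
$$
Fix $t_0\in(0,T)$ such that $\tau_0=T-t_0\le1$ is smaller than a constant determined in Step 3. Then take $\eps$ smaller than the constants required in Steps 2 and 3, and so small that $J(\cdot,t_0)>0$. The last condition can be met because $J>0$ where $u\le\theta\kappa\tau^{-\beta}$, while the set $\{u\ge\theta\kappa\tau^{-\beta}\}$ is compact on compact time intervals.

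It suffices to prove that $J>0$ on $\R^N\times[t_0,T)$. Indeed, $a\ge\eps/\tau$, and \eqref{keyest} is trivial where its right side is negative.

Suppose this fails. By the same compactness, there are a first time $t>t_0$ and a point $x$ with $J(x,t)=0$. Then $J(\cdot,t)\ge0$, and at $(x,t)$
\begin{equation}\label{touch}
u>\theta\kappa\tau^{-\beta},\qquad J_t\le0,\qquad L_NJ=-C_{N,s}Q,
\end{equation}
where
$$
Q=\int_{\R^N}\frac{J(x+z,t)}{|z|^{N+2s}}\,dz\in[0,\infty).
$$
From now on we omit $t$ from the notation. Put $w=\tau^\beta u(x)$. We use \eqref{system}, the equality $\zeta(x)=a\tau^{-\beta}(w-\theta\kappa)$, and $a'/a=\tau^{-1}-\delta\tau^{\delta-1}$. They give
$$
\frac{J_t+L_NJ}{a}=\tau^{-\beta-1}\big[g(w)+\delta\tau^\delta(w-\theta\kappa)\big]-c_0E(x),
$$
where, since $p\theta=p-1$ and $(1+\beta)\theta=1$,
$$
g(w)=(pw^{p-1}-1)(w-\theta\kappa)-w^p+\beta\theta\kappa
=\big((p-1)w^{p-1}-1\big)(w-\kappa).
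$$
Both factors change sign at $w=\kappa$, so $g\ge0$. On the interval $[\theta\kappa,\frac{1+\theta}2\kappa]$ we have $g\ge c$, and to its right we have $w-\theta\kappa\ge cw$. Thus the square bracket is at least $c_1\tau^\delta w$. By \eqref{touch},
\begin{equation}\label{lowerE}
\frac{C_{N,s}}{a}\,Q+c_1\tau^{\delta-1}u(x)\le c_0E(x).
\end{equation}

\smallskip
\emph{Step 2.} In this step we prove that
\begin{equation}\label{upperE}
E(x)\le2\tau Q+C\tau^{-s}u(x).
\end{equation}

Let $\ell=\sqrt\tau$. For $y'\in\R^n$ we have $\int_{\R^2}\zeta(y',y'')\,dy''=2\pi u(y')$. By \eqref{average}, the integral of $\zeta$ over any ball of radius $r\ge\ell$ in $\R^N$ is therefore at most $Cr^n\tau^{-\beta}$. Summing over dyadic shells and using \eqref{touch}, we obtain
\begin{equation}\label{far}
\int_{|z|\ge\ell}\frac{\zeta(x+z)}{|z|^{n+2s}}\,dz\le C\ell^{-2s}\tau^{-\beta}\le C\tau^{-s}u(x).
\end{equation}

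For the remaining part, let $\mu=1-s$ and
$$
k(z)=\ell^{-\mu}|z|^{\mu-N}\mathbf 1_{\{|z|<\ell\}},\qquad P=\int k(z)\zeta(x+z)\,dz<\infty .
$$
Then $\int k=C$. For $|z|<\ell$,
\begin{equation}\label{kineq}
|z|^{-n-2s}\le\ell^{2-2s}k(z),\quad k(z)\le\ell^{2s}|z|^{-N-2s},\quad |z|^{1-N}\le\ell\,k(z).
\end{equation}
Since $\zeta\le J+au$,
\begin{equation}\label{P}
P\le\ell^{2s}Q+a\int k(z)u(x+z)\,dz .
\end{equation}
If $|x|\ge2\ell$, then \eqref{pointwise} gives $u(x+z)\le C\tau^{-\beta}\le Cu(x)$ for $|z|<\ell$. If $|x|<2\ell$, then $|\nabla u(y)|=|y|\zeta(y)\le3\ell\zeta(y)$ in $B_\ell(x)$, and
\begin{align*}
\int k(z)\big(u(x+z)-u(x)\big)dz
&\le3\ell\int_0^1\!\!\int k(z)|z|\,\zeta(x+\vartheta z)\,dz\,d\vartheta\\
&=3\ell^{1-\mu}\int_{|z|<\ell}|z|^{\mu+1-N}\zeta(x+z)\int_{|z|/\ell}^1\frac{d\vartheta}{\vartheta^{\mu+1}}\,dz\\
&\le\frac{3\ell}{\mu}\int_{|z|<\ell}|z|^{1-N}\zeta(x+z)\,dz\le\frac{3\ell^2}{\mu}P .
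\end{align*}
In both cases the integral in \eqref{P} is at most $Cu(x)+3\ell^2P/\mu$. We have $a\ell^2\le e\eps$, and we require $e\eps\le\mu/6$. Then \eqref{P} yields
$$
P\le2\ell^{2s}Q+C\ell^{-2}u(x).
$$
By \eqref{kineq}, the part of $E(x)$ with $|z|<\ell$ is at most $\ell^{2-2s}P$. Together with \eqref{far}, this proves \eqref{upperE}.

\smallskip
\emph{Step 3. The contradiction.}
We also require $2ec_0\eps\le C_{N,s}$, so that $C_{N,s}/a\ge2c_0\tau$. Then \eqref{lowerE} and \eqref{upperE} give $c_1\tau^{\delta-1}\le C\tau^{-s}$, that is,
$$
c_1\le C\tau^\delta\le C\tau_0^\delta .
$$
This is false when $\tau_0$ is small, and the proposition follows. \qed

\section{Single-point blow-up}

Proposition \ref{key} shows that, outside a paraboloid, $u$ is smaller than $\kappa\tau^{-\beta}$ by a fixed factor. We now improve this by means of a supersolution. The estimate is stated for all $p>1$, since it is needed again in Section 5. From here on, constants may depend on $u$.

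\begin{proposition}\label{outer}
Let $u_0$ be radially decreasing and $T<\infty$. Let $0<\gamma\le\beta$ and $\gamma<1+n/2$. Then, for $t$ close to $T$,
\begin{equation}\label{outerest}
u(x,t)\le C\tau^{\gamma-\beta}\big(1+|x|^{-2\gamma}\big),\quad |x|\ge\sqrt\tau .
\end{equation}
\end{proposition}

\noindent{\bf Proof.} \emph{Step 1. The barrier.}
By \eqref{keyest}, the function $(u-\theta\kappa\tau^{-\beta})e^{\eps r^2/2\tau}$ is nonincreasing in $r$. At $r=\sqrt\tau$ it is at most $C\tau^{-\beta}$, by \eqref{pointwise}. Fix $\theta<\theta_1<\theta_2<1$. It follows that, for some $R\ge1$,
\begin{equation}\label{confined}
u(x,t)\le\theta_1\kappa\tau^{-\beta},\quad |x|\ge R\sqrt\tau,\ t_0\le t<T.
\end{equation}
Choose $\nu\in(0,1)$ and then $\eta>0$ such that
$$
\nu\le\gamma/\beta,\qquad \gamma+\nu<1+n/2,\qquad
\theta_2\big(1+\eta(2R)^{2\nu}\big)^{-\gamma/\nu}>\theta_1 .
$$
For a small $\rho$ with $0<\rho^2\le T-t_0$, define
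$$
d(x)=\frac{\rho|x|}{\sqrt{\rho^2+|x|^2}},\qquad
\Theta=\frac{\tau^\nu}{\tau^\nu+\eta\,d^{2\nu}},\qquad
W=\theta_2\kappa\,\tau^{-\beta}\,\Theta^{\gamma/\nu}.
$$
In Steps 1 and 2 the constants do not depend on $\rho$. We have
$$
2^{-1/2}\min(|x|,\rho)\le d\le\min(|x|,\rho),\qquad |\nabla d|\le1,\qquad |D^2d|\le C/d .
$$
We claim that, for $\rho$ small,
\begin{equation}\label{claimW}
u<W\quad\mbox{in }\ \{|x|\ge R\sqrt\tau,\ 0<\tau\le\rho^2\}.
\end{equation}

By the choice of $\eta$, we have $W>\theta_1\kappa\tau^{-\beta}$ wherever $d\le2R\sqrt\tau$. By \eqref{confined}, inequality \eqref{claimW} holds at these points. They include all the points of the region with $\tau=\rho^2$ or $|x|\le2R\sqrt\tau$. On compact time intervals \eqref{claimW} also holds for large $|x|$, since $W$ has a positive lower bound. So if \eqref{claimW} fails, there are a first time $t$ and a point $x$ with $d=d(x)>2R\sqrt\tau$ such that
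$$
u(x,t)=W(x,t),\qquad u_t(x,t)\ge W_t(x,t),
$$
and $u(y,t)\le W(y,t)$ for $|y|\ge R\sqrt\tau$.

\smallskip
\emph{Step 2. Two estimates at the touching point.}
Since $\gamma\le\beta$ and $\nu\le\gamma/\beta$,
$$
\frac{W_t}{W}=\frac{\beta-\gamma(1-\Theta)}{\tau}\ge\frac{\beta\Theta}{\tau},\qquad
W^{p-1}=\theta_2^{p-1}\,\frac{\beta}{\tau}\,\Theta^{\gamma/(\nu\beta)}\le\theta_2^{p-1}\,\frac{\beta\Theta}{\tau}.
$$
Also $\Theta\ge c(\tau/d^2)^\nu$ at $x$, because $d^2\ge\tau$. Omitting $t$, we get
\begin{equation}\label{gain}
-Lu(x)\ge(W_t-W^p)(x)\ge c\,d^{-2}\Big(\frac{d^2}{\tau}\Big)^{1-\nu}W(x).
\end{equation}

Next we bound $-Lu(x)$ from above. We have $u\le W+u\mathbf 1_{B_{R\sqrt\tau}}$, with equality at $x$, and the ball $B_{R\sqrt\tau}$ is at distance at least $d/2$ from $x$. Hence
$$
-Lu(x)\le-LW(x)+Cd^{-n-2s}\int_{B_{R\sqrt\tau}}u .
$$
By \eqref{average}, the last integral is at most $C\tau^{n/2-\beta}\le C\int_{B_{\sqrt\tau}}W$. To estimate $-LW(x)$, note that $|D^2W|\le Cd^{-2}W(x)$ in $B_{d/2}(x)$, and that $W(y)\le CW(x)$ for $|y|\ge d/2$. For $|y|<d/2$ we have $|x-y|\ge d/2$. Therefore
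\begin{equation}\label{loss}
-Lu(x)\le Cd^{-2s}W(x)+Cd^{-n-2s}\int_{B_d}W .
\end{equation}
Let $\gamma'=\max(\gamma+\nu-1,0)$. Then $0\le\gamma'\le\gamma$, $\gamma'<n/2$ and $\gamma-\gamma'\le1-\nu$. For $|y|\le d\le\rho$ we have $W(y)\le C\tau^{-\beta}(\tau/|y|^2)^{\gamma'}$, whereas $W(x)\ge c\tau^{-\beta}(\tau/d^2)^\gamma$. Thus
$$
\int_{B_d}W\le Cd^n\tau^{-\beta}\Big(\frac{\tau}{d^2}\Big)^{\gamma'}\le Cd^n\Big(\frac{d^2}{\tau}\Big)^{1-\nu}W(x).
$$
We insert this in \eqref{loss} and compare with \eqref{gain}. The result is $c\le Cd^{2-2s}\le C\rho^{2-2s}$, which is false for small $\rho$. This proves \eqref{claimW}.

\smallskip
\emph{Step 3.} Fix such a $\rho$. Since $W\le C\tau^{\gamma-\beta}d^{-2\gamma}$, we obtain \eqref{outerest} for $|x|\ge R\sqrt\tau$. For $\sqrt\tau\le|x|\le R\sqrt\tau$ it follows from \eqref{pointwise}. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{thm1}.}
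Since $p>p_*$, we may take $\gamma=\beta$ in Proposition \ref{outer}. For $t$ close to $T$, this gives \eqref{upper} in the region $|x|\ge\sqrt\tau$. If $|x|\le\sqrt\tau\le1$, then \eqref{pointwise} gives $u\le C|x|^{-2\beta}$. For $t$ away from $T$ the solution is bounded. Hence \eqref{upper} holds, and $B(u)\subset\{0\}$. Finally $0\in B(u)$, because $u(0,t)=M(t)\to\infty$. \qed

\section{Global blow-up}

No symmetry is assumed in this section, except in Remark \ref{smallp}. We bound the width of the peak from below. For $0<t<T$ let
$$
\Lambda(t)=\sup_{x\in\R^n,\ |e|=1}\big(-u_{ee}(x,t)\big)>0,\qquad
\sigma(t)=\frac{\Lambda(t)}{M(t)^q},\qquad q=1+\frac{p-1}{s}.
$$
The quantity $\sigma$ is scale invariant. The assumption $s<1$ enters through the inequality $q>p$. Note that $\beta p=\beta+1$ and $\beta q=\beta+1/s$.

By the convexity of $u\mapsto u^p$, we have $(u^p)_{ee}\ge pu^{p-1}u_{ee}$ and $L(u^p)\le pu^{p-1}Lu$. Hence both $f=-u_{ee}$ and $f=u^p$ satisfy
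\begin{equation}\label{sub}
f_t+Lf\le pu^{p-1}f .
\end{equation}
In particular,
\begin{equation}\label{Lambda}
\Lambda(t)\le\Lambda(t_1)\exp\Big(p\int_{t_1}^tM^{p-1}\Big),\quad 0<t_1\le t<T.
\end{equation}
At a maximum point $x_t$ of $u(\cdot,t)$ we have
\begin{equation}\label{parab}
0\le M-u(x_t+z,t)\le\min\big(M,\Lambda|z|^2/2\big).
\end{equation}
Therefore $0\le Lu(x_t,t)\le C_1\Lambda^sM^{1-s}=C_1\sigma^sM^p$, with $C_1=C_1(n,s)$. The function $M$ is locally Lipschitz, and $M'(t)=u_t(x_t,t)$ wherever $M'$ exists. Thus
\begin{equation}\label{M}
(1-C_1\sigma^s)M^p\le M'\le M^p\quad\mbox{a.e.}
\end{equation}
If $T<\infty$, put $Y=\beta M^{1-p}$. Then $Y\to0$ as $t\to T$, and $Y'=-M'/M^p$. So $\tau-Y$ is nonincreasing in $t$, and
\begin{equation}\label{Y}
0\le\tau-Y(t)\le C_1\int_t^T\sigma^s .
\end{equation}
The first inequality says that $M\ge\kappa\tau^{-\beta}$. Consequently
\begin{equation}\label{sigma}
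\sigma\le C\Lambda\,\tau^{\beta+1/s}.
\end{equation}

Define $\sigma_0>0$ by $qC_1\sigma_0^s=(q-p)/2$.

\begin{lemma}\label{flat}
We have $u_0\in\mathcal G$ if and only if $\sigma(t_1)<\sigma_0$ for some $t_1\in(0,T)$. In that case, as $t\to T$,
\begin{equation}\label{flatest}
\Lambda=O(\tau^{-\beta-1}),\qquad M^{p-1}=\frac{\beta}{\tau}+O(\tau^{-s}).
\end{equation}
\end{lemma}

\noindent{\bf Proof.} \emph{Step 1.} Suppose $\sigma(t_1)<\sigma_0$. Let $\bar\Lambda(t)$ be the right side of \eqref{Lambda}, and let $\bar\sigma=\bar\Lambda M^{-q}\ge\sigma$. By \eqref{M},
$$
\frac{\bar\sigma'}{\bar\sigma}\le M^{p-1}\big(p-q+qC_1\bar\sigma^s\big).
$$
Hence $\bar\sigma<\sigma_0$ on $[t_1,T)$, and there $\bar\sigma'/\bar\sigma\le-\frac{q-p}2M^{p-1}$. Since $C_1\sigma_0^s<1/2$, we get $M'\ge M^p/2$, so $T<\infty$.

Now $M^{p-1}\ge\beta/\tau$ gives $\bar\sigma^s\le C\tau^{\alpha}$ for some $\alpha>0$. By \eqref{Y}, $M^{p-1}=\beta/Y=\beta/\tau+O(\tau^{\alpha-1})$. Then \eqref{Lambda} gives $\Lambda\le C\tau^{-\beta-1}$, and \eqref{sigma} gives $\sigma^s\le C\tau^{1-s}$. A second use of \eqref{Y} proves \eqref{flatest}. In particular $u_0\in\mathcal G$.

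\smallskip
\emph{Step 2.} Suppose $u_0\in\mathcal G$. By \eqref{rate} there are times $t_j=T-\tau_j\to T$ with $\tau_j-Y(t_j)=o(\tau_j)$. Fix $\vartheta\in(0,1/2)$. Since $\tau-Y$ is nonnegative and nonincreasing,
$$
\tau M^{p-1}\to\beta\quad\mbox{uniformly for }\vartheta\tau_j\le\tau\le\tau_j,\mbox{ as }j\to\infty.
$$
For large $j$, Lemma \ref{reg} gives $\Lambda\le C\tau_j^{-\beta-1/s}$ at $\tau=\tau_j/2$. By \eqref{Lambda} and \eqref{sigma}, at $\tau=\vartheta\tau_j$ we obtain
$$
\Lambda\le C\vartheta^{-\beta-1}\tau_j^{-\beta-1/s},\qquad \sigma\le C\vartheta^{1/s-1},
$$
for large $j$, with $C$ independent of $\vartheta$. The last bound is less than $\sigma_0$ when $\vartheta$ is small. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{thm2}.}

\emph{Step 1. Openness.}
Let $u_0\in\mathcal G$, and take $t_1$ with $\sigma(t_1)<\sigma_0$. If a sequence of data converges uniformly to $u_0$, the corresponding solutions eventually exist beyond $t_1$ and converge uniformly on $[0,t_1]$. By Lemma \ref{reg}, their third derivatives at time $t_1$ are uniformly bounded. So their second derivatives at time $t_1$ converge uniformly, and the values $\sigma(t_1)$ converge. By Lemma \ref{flat}, $\mathcal G$ is open.

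\smallskip
\emph{Step 2. Almost every multiple.}
Let $u^A$ be the solution with datum $A\varphi$, and let $T(A)$ be its existence time. The function $T(\cdot)$ is nonincreasing, so it is differentiable almost everywhere in the interval where it is finite. Fix a point $A$ of differentiability, and put $t_1=T(A)/2$. There are $K,h_0>0$ such that
$$
T(A+h)\ge T(A)-Kh>t_1,\quad 0\le h\le h_0 .
$$

Let $A\le B<B'\le A+h_0$, $v=u^B$ and $D=u^{B'}-u^B$. By convexity,
$$
D_t+LD\ge pv^{p-1}D .
$$
Since $(B'/B)v$ is a subsolution of the equation in \eqref{main} with datum $B'\varphi$, we also have $D\ge(B'-B)v/B$. At time $t_1$, Lemma \ref{reg} and the bound $v\le u^{A+h_0}$ give $v^p+|D^2v|\le Cv$, with $C$ independent of $B$. Comparing the subsolutions in \eqref{sub} with $D$, we conclude that
\begin{equation}\label{diffA}
(B'-B)\max\big\{(u^B)^p,\,-u^B_{ee}\big\}\le C\big(u^{B'}-u^B\big),\quad t_1\le t<T(B').
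\end{equation}

Let $t=T(A)-\tau$ with $\tau$ small, and put $h=\tau/(3K)$. Then $t<T(A+2h)$. For fixed $x$, the function $F(B)=u^B(x,t)$ is positive and nondecreasing on $[A,A+2h]$. By \eqref{diffA}, $F'\ge cF^p$ almost everywhere. Thus $F^{1-p}$ is positive and nonincreasing, with derivative at most $-c$ almost everywhere. Integrating over $[A+h,A+2h]$ gives $F(A+h)\le Ch^{-\beta}$. Now \eqref{diffA} with $B=A$ and $B'=A+h$ yields
$$
-u^A_{ee}(x,t)\le Ch^{-\beta-1}\le C\tau^{-\beta-1}.
$$
By \eqref{sigma}, $\sigma\to0$ for the solution $u^A$, and so $A\varphi\in\mathcal G$.

If $u_0\in\mathcal B$, then $Au_0\in\mathcal B$ for all $A\ge1$. Hence $Au_0\in\mathcal G$ for values of $A$ arbitrarily close to $1$. This proves density and completes the proof of (i).

\smallskip
\emph{Step 3. The lower bound.}
Let $u_0\in\mathcal G$ and $p\le p_*$. Since $u_t+Lu\le M^{p-1}u$, \eqref{flatest} gives
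$$
u(t)\le\exp\Big(\int_0^tM^{p-1}\Big)S(t)u_0\le C\tau^{-\beta}S(t)u_0 .
$$
The function $S(t)u_0$ vanishes at infinity, uniformly for $0\le t\le T$. Since $M\ge\kappa\tau^{-\beta}$, the maximum points $x_t$ remain in a bounded set. By \eqref{parab} and \eqref{flatest}, $u\ge M/2$ in $B_{c\sqrt\tau}(x_t)$. Hence, for some $R_0,\tau_1>0$,
\begin{equation}\label{source}
\int_{B_{R_0}}u^p(y,t)\,dy\ge c\,\tau^{\frac n2-\beta-1},\quad 0<\tau\le\tau_1 .
\end{equation}
On the other hand, \eqref{duhamel} and \eqref{kernel} give
\begin{equation}\label{feed}
u(x,t)\ge\frac{c}{(1+|x|)^{n+2s}}\int_0^t(t-t')\int_{B_{R_0}}u^p(y,t')\,dy\,dt'.
\end{equation}
If $T-t'\ge2\tau$, then $t-t'\ge(T-t')/2$. By \eqref{source}, the double integral is at least
$$
c\int_{2\tau}^{\tau_1}\vartheta^{\frac n2-\beta}d\vartheta\ge cH(\tau)
$$
for small $\tau$. This proves (ii). \qed

\begin{remark}\label{smallp}
If $p\le1+\frac{2s}{n+2s}$, then $B(u)=\R^n$ for every radially decreasing $u_0\in\mathcal B$.
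\end{remark}

Indeed, let $t_j$ be the first time at which $M=2^j$, and let $h_j=2^{-j(p-1)}$. For large $j$, Lemma \ref{reg} and the equation give $|\nabla u|\le C2^jh_j^{-1/2s}$ and $|u_t|\le C2^jh_j^{-1}$ on $[t_j-h_j,t_j]$. So $u\ge2^{j-1}$ for $|x|\le ch_j^{1/2s}$ and $t_j-ch_j\le t\le t_j$. By \eqref{Y}, $\tau\ge\beta h_j$ at these times. Since $\beta\ge1+\frac n{2s}$,
$$
\int_{t_j-h_j}^{t_j}\tau\int_{B_1}u^p\,dx\,dt\ge c\,h_j^{1+\frac n{2s}-\beta}\ge c .
$$
As $t_j-h_j\to T$, it follows that $\int_0^T\tau\int_{B_1}u^p\,dx\,dt=\infty$. Inequality \eqref{feed} with $R_0=1$ and monotone convergence give $u(x,t)\to\infty$ for every $x$.

\section{Blow-up profiles}

For radially decreasing data in $\mathcal G$, Sections 2 and 4 bound the curvature of the peak from both sides. We show that the rescaled curvature has a limit, and that this limit determines the profile.

\medskip

\noindent{\bf Proof of Theorem \ref{thm3}.}

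\emph{Step 1. The curvature at the origin.}
As in Section 2, regard $Z=\tau^{\beta+1}\zeta$ as a function on $\R^N$, and let $S_N(t)=e^{-tL_N}$. We consider only times close to $T$. Since $0\le\zeta\le\Lambda$, the function $Z$ is bounded. By \eqref{system},
$$
Z_t+L_NZ=VZ,\qquad V=p\big(u^{p-1}-\beta/\tau\big).
$$
From \eqref{parab} with $x_t=0$ and \eqref{flatest},
$$
|V|\le C\tau^{-s}+C\tau^{-1}\min\big(1,|x|^2/\tau\big)\le C\tau^{-s}+C\tau^{-1-s/2}|x|^s .
$$
By \eqref{kernel} in dimension $N$, we have $S_N(h)|\cdot|^s(x)\le|x|^s+Ch^{1/2}$. Let $t_1=T-\tau_1<t$. Duhamel's formula gives
\begin{align*}
\big|Z(x,t)-[S_N(t-t_1)Z(t_1)](x)\big|
&\le C\int_\tau^{\tau_1}\big(\vartheta^{-s}+\vartheta^{-\frac{1+s}2}+|x|^s\vartheta^{-1-\frac s2}\big)d\vartheta\\
&\le C\tau_1^{\frac{1-s}2}+C\big(|x|^2/\tau\big)^{s/2}.
\end{align*}
For fixed $t_1$, the function $[S_N(t-t_1)Z(t_1)](x)$ has a limit as $(x,t)\to(0,T)$. Since $\tau_1$ is arbitrarily small, $Z(0,t)$ converges to a number $Z_*$, and
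\begin{equation}\label{Z}
|Z(x,t)-Z_*|\le C\big(|x|^2/\tau\big)^{s/2}+o(1)\quad\mbox{as }(x,t)\to(0,T).
\end{equation}
Letting $r\to0$ in \eqref{keyest}, we find $Z_*\ge\eps\kappa(1-\theta)>0$. Set $b=Z_*/(2\beta\kappa)$.

\smallskip
\emph{Step 2. The region $|x|\le R\sqrt\tau$.}
For small $\lambda>0$ let
$$
U_\lambda(x,\vartheta)=\lambda^{2\beta}u(\lambda x,T-\lambda^2\vartheta),\quad x\in\R^n,\ 0<\vartheta<T/\lambda^2 .
$$
Then
\begin{equation}\label{rescaled}
-\partial_\vartheta U_\lambda+\lambda^{2-2s}LU_\lambda=U_\lambda^p .
\end{equation}
For $\lambda^2\vartheta$ small we have $U_\lambda\le C\vartheta^{-\beta}$ and $|\nabla U_\lambda|\le C|x|\vartheta^{-\beta-1}$. For each $\chi\in C_c^\infty(\R^n)$, \eqref{rescaled} shows that $\int U_\lambda\chi\,dx$ is locally Lipschitz in $\vartheta>0$, uniformly in $\lambda$. Together with the gradient bound, this makes $U_\lambda$ equicontinuous on compact subsets of $\R^n\times(0,\infty)$.

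Let $U$ be a locally uniform limit along a sequence $\lambda\to0$. Then $-U_\vartheta=U^p$, and so
$$
U(x,\vartheta)=\kappa\big(\vartheta+\Phi(x)\big)^{-\beta}\quad\mbox{with }0\le\Phi(x)\le\infty .
$$
By \eqref{flatest}, $\Phi(0)=0$. The definition of $Z$ gives
$$
\vartheta^{\beta+1}\big(U_\lambda(0,\vartheta)-U_\lambda(x,\vartheta)\big)=\int_0^{|x|}rZ(\lambda r,T-\lambda^2\vartheta)\,dr .
$$
By \eqref{Z}, therefore,
$$
\Big|\vartheta^{\beta+1}\big(U(0,\vartheta)-U(x,\vartheta)\big)-\tfrac12Z_*|x|^2\Big|\le C|x|^{2+s}\vartheta^{-s/2}.
$$
Letting $\vartheta\to\infty$, we obtain $\beta\kappa\Phi(x)=Z_*|x|^2/2$. The limit is thus unique:
\begin{equation}\label{limit}
U_\lambda\to U=\kappa(\vartheta+b|x|^2)^{-\beta}\quad\mbox{locally uniformly in }\R^n\times(0,\infty).
\end{equation}
The choice $\vartheta=1$, $\lambda=\sqrt\tau$ proves the first assertion.

\smallskip
\emph{Step 3. The case $p>p_*$.}
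By \eqref{upper} and \eqref{flatest},
$$
U_\lambda\le C(\vartheta+|x|^2)^{-\beta}+C\lambda^{2\beta},\quad 0<\vartheta\le1 .
$$
Let $\chi\in C_c^\infty(\R^n\setminus\{0\})$. Since $L\chi$ is bounded and integrable, \eqref{rescaled} gives
$$
\Big|\frac{d}{d\vartheta}\int U_\lambda\chi\,dx\Big|\le C_\chi\Big(1+\int_{B_1}(\vartheta+|x|^2)^{-\beta}dx\Big).
$$
The right side is integrable on $(0,1)$, because $\beta<1+n/2$. With \eqref{limit}, this shows that $\int U_\lambda\chi\to\int U\chi$ uniformly for $0<\vartheta\le1$.

Take $\chi\ge0$ with integral one, supported in a thin annulus just inside or just outside the unit sphere. By Lemma \ref{mono}, the value of $U_\lambda$ on the unit sphere lies between the two corresponding averages. Since $U$ is uniformly continuous near that sphere, $U_\lambda\to U$ uniformly on $\{|x|=1\}\times(0,1]$. By \eqref{limit}, the same holds on $\{|x|\le1\}\times\{1\}$. On these two sets $U$ has a positive lower bound. For a point $(x,t)$ near $(0,T)$, the choice $\lambda=\max(|x|,\sqrt\tau)$ now gives (i).

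\smallskip
\emph{Step 4. The case $p\le p_*$.}
Fix $\gamma$ with $n/2<\gamma<1+n/2\le\beta$. By Proposition \ref{outer}, for $R\ge1$ and any bounded continuous $f\in L^1(\R^n)$,
$$
\tau^{\beta-\frac n2}\int_{|x|\ge R\sqrt\tau}u|f|\,dx\le C\tau^{\gamma-\frac n2}\|f\|_1+CR^{n-2\gamma}\|f\|_\infty .
$$
Combining this with Step 2 and letting $R\to\infty$, we get
\begin{equation}\label{dirac}
\lim_{t\to T}\tau^{\beta-\frac n2}\int_{\R^n}uf\,dx=mf(0).
\end{equation}
Let $0\le\chi\in C_c^\infty(\R^n\setminus\{0\})$, $\chi\not\equiv0$, and $I(t)=\int u\chi\,dx$. We apply \eqref{dirac} to $f=-L\chi$, for which $f(0)=C_{n,s}\int\chi(y)|y|^{-n-2s}dy$. The equation gives
$$
I'=\big(mf(0)+o(1)\big)\tau^{\frac n2-\beta}+v(t)I,\qquad v=\frac1I\int u^p\chi\,dx .
$$
By Proposition \ref{outer}, $0\le v\le C\tau^{\gamma/\beta-1}$, which is integrable up to $T$. Multiply by $\exp\int_t^Tv$ and integrate. Since $H(\tau)\to\infty$, we obtain $I/H(\tau)\to mf(0)$. Thus $u/H(\tau)$ converges to $C_{n,s}m|x|^{-n-2s}$ in the sense of distributions on $\R^n\setminus\{0\}$. The functions are radially decreasing and the limit is continuous, so the convergence is locally uniform. This proves (ii). \qed

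\section{Appendix}

The function $u\mapsto u^p$ need not be smooth at $u=0$. The first lemma shows that this causes no loss of regularity.

\begin{lemma}\label{reg}
Let $u$ solve \eqref{main}. Let $0<h\le t<T$, and suppose that $hM^{p-1}\le K$ on $[t-h,t]$. Then for every integer $k\ge1$,
$$
|D_x^ku(x,t)|\le C(n,s,p,k,K)\,h^{-k/2s}\,u(x,t).
$$
\end{lemma}

\noindent{\bf Proof.} After a time translation and a scaling we may assume that $t=h=1$, so that $u^{p-1}\le K$ on $[0,1]$. Let $\omega=S(1)u(0)$. For $0\le t'\le1$ we have $S(t')u(0)\le u(t')\le e^KS(t')u(0)$. By \eqref{kernel},
$$
|D^j\omega|\le C_j\omega,\qquad S(t')\omega\le C\omega\quad(0\le t'\le1),
$$
and
$$
C^{-1}\le u(t')/\omega\le C\quad(1/2\le t'\le1).
$$
For $\alpha\ge0$ let $X^\alpha$ be the space of functions $f$ with $f/\omega\in C_b^\alpha(\R^n)$. For an integer $j$, its norm is equivalent to $\sum_{i\le j}\|D^if/\omega\|_\infty$. By \eqref{kernel}, for $0<t'\le1$ the operator $S(t')$ maps $X^j$ to $X^j$ with norm at most $C$, and to $X^{j+1}$ with norm at most $C(t')^{-1/2s}$. Interpolation gives
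$$
\|S(t')f\|_{X^{\alpha+s}}\le C(t')^{-1/2}\|f\|_{X^\alpha},\quad \alpha\ge0 .
$$
Moreover $u^p/\omega=\omega^{p-1}(u/\omega)^p$, and all derivatives of $\omega^{p-1}$ are bounded. So a bound for $u$ in $X^\alpha$ on $[t_1,1]\subset[1/2,1]$ gives a bound for $u^p$ in $X^\alpha$ there. Duhamel's formula then bounds $u$ in $X^{\alpha+s}$ on $[t_2,1]$, for any $t_2\in(t_1,1)$. Starting from $\alpha=0$, we reach $X^k$ in finitely many steps. \qed

\medskip

It follows that $u$, $u^p$ and $Lu$ have bounded $x$-derivatives of every order on compact subintervals of $(0,T)$. By interpolation these derivatives are continuous in $t$ in the uniform norm. The equation then gives $u\in C^1((0,T);C_b^k(\R^n))$ for every $k$.

The first identity in the next lemma is a form of Bochner's relation; see \cite{DKK}. We use the same letter for a radial function in dimensions $n$ and $N=n+2$.

\begin{lemma}\label{lift}
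Let $f$ be smooth and radially decreasing, and bounded together with all its derivatives. Let $\zeta=-f_r/r$. Then $f$ and $\zeta$ are smooth on $\R^N$ with bounded derivatives, and for some $c_0=c_0(n,s)>0$,
$$
-\frac1r\,\partial_r(Lf)=L_N\zeta,\qquad
L_Nf(x)=Lf(x)+c_0\int_{\R^N}\frac{\zeta(y)}{|x-y|^{n+2s}}\,dy .
$$
\end{lemma}

\noindent{\bf Proof.} The functions $f(r)$ and $\zeta(r)=-\int_0^1f''(\vartheta r)\,d\vartheta$ are smooth and even in $r$, with bounded derivatives. This gives the first assertion.

Let $F=e^{h\Delta_n}f$. On radial functions,
$$
\frac1r\,\partial_r\Delta_n=\Delta_N\,\frac1r\,\partial_r,\qquad \Delta_n=\Delta_N-\frac2r\,\partial_r .
$$
By the uniqueness of bounded solutions of the heat equation, $-F_r/r=e^{h\Delta_N}\zeta$. Hence $\partial_hF=\Delta_NF+2e^{h\Delta_N}\zeta$, and so
$$
e^{h\Delta_n}f=e^{h\Delta_N}f+2h\,e^{h\Delta_N}\zeta .
$$
We insert these two relations in the formula
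$$
(-\Delta)^sf=\frac{s}{\Gamma(1-s)}\int_0^\infty\big(f-e^{h\Delta}f\big)\frac{dh}{h^{1+s}},
$$
which holds in every dimension. The first relation gives the first identity. The second gives
$$
L_Nf-Lf=\frac{2s}{\Gamma(1-s)}\int_0^\infty h^{-s}e^{h\Delta_N}\zeta\,dh .
$$
Since $\zeta\ge0$, we may integrate the Gaussian kernel in $h$ first. The result is a positive multiple of $|x-y|^{2-2s-N}=|x-y|^{-n-2s}$. \qed

\end{document}
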